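\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{\bar\nabla}
\newcommand{\jX}{\langle X\rangle}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Persistent Singularities]{Persistent Singularities of Mean Curvature Flow from Smooth Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth embedded hypersurfaces whose level set flow does not fatten and is nevertheless singular at every time in an interval. The examples are closed in $\mathbb{S}^{n+1}$ for $n\ge14$, and complete in $\R^{n+1}$ for $n\ge13$. In the second case the flow is singular at all sufficiently late times.
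\end{abstract}

\maketitle

\section{Introduction}

A mean curvature flow (MCF) in a Riemannian manifold of dimension $n+1$ is a family of embedded hypersurfaces $\{M_t\}$ whose normal velocity is the mean curvature vector:
\[
(\partial_t p)^\perp=\vec H_{M_t}(p).
\]
The flow of a smooth hypersurface $M$ can become singular in finite time. It is then continued by the level set flow \cite{CGG,ES}, a family of closed sets which contains the support of every Brakke flow starting from $M$ \cite{Il94}. The evolution is regarded as unique if it does not fatten, that is, if these sets have no interior.

This article concerns what happens after the first singularity, where the local models are flows coming out of cones. L.~Chen \cite{Ch1} proved that a flow coming out of a rotationally symmetric double cone inherits the symmetry, provided the flow is smooth at positive times (see also \cite{Ch2}). Behind this hypothesis lies a basic question: does a flow become smooth again after a singularity, at least at almost every time? For singular initial data it need not, since the area-minimizing Simons cone \cite{BDG} does not move. We show that the answer is negative even when the initial hypersurface is smooth and its evolution is unique. The obstruction is an inherited symmetry.

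\begin{thm}\label{t:S}
Let $n\ge14$. There are $T>0$ and a union $\cA\subset\mathbb{S}^{n+1}$ of two great spheres of codimension at least $6$ with the following property. For every $t_0\in(0,T)$ there is a closed, embedded, real analytic hypersurface $M$ in the round sphere $\mathbb{S}^{n+1}$ whose level set flow $\{M_t\}$ satisfies:
\begin{enumerate}
\item For $t\le T$ the sets $M_t\setminus\cA$ form a smooth embedded MCF. In particular, the flow does not fatten on $[0,T]$.
\item For every $t\in[t_0,T]$, neither $M_t$ nor the closure of $M_t\setminus\cA$ is an embedded $C^1$ hypersurface.
\end{enumerate}
\end{thm}

In Euclidean space the singularities can last forever.

\begin{thm}\label{t:E}
Let $n\ge13$. There are a union $\cA\subset\R^{n+1}$ of two linear subspaces of codimension at least $6$, and a properly embedded real analytic hypersurface $M\subset\R^{n+1}$ with $|A|(X)\le C/(1+|X|)$, such that conclusion (1) of Theorem \ref{t:S} holds for all times and conclusion (2) holds for every $t\ge1$.
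\end{thm}

\begin{rem}
The hypersurfaces are explicit; see \eqref{e:F}. We prove (2) for every closed set between $M_t\setminus\cA$ and $M_t$, which includes the time slices of the inner and outer flows. We expect that at almost every time the singularities are modeled on minimizing quadratic cones, possibly with a Euclidean factor, but we do not identify the tangent flows.
\end{rem}

Taking products gives large singular sets in every time slice.

\begin{cor}\label{c:prod}
For $n\ge13$ there is a smooth properly embedded hypersurface of bounded curvature in $\R^{n+1}$ whose level set flow never fattens and, at every time $t\ge1$, is singular along an affine subspace of dimension $n-13$.
\end{cor}

\begin{rem}
Our examples admit an isometry which exchanges their two sides, and a closed hypersurface of $\R^{n+1}$ has no such isometry. Thus we do not decide whether closed Euclidean hypersurfaces can develop persistent singularities. We also do not expect the dimensions $13$ and $14$ to be optimal.
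\end{rem}

Smoothness at almost every time is known in several cases. White \cite{Wh00} proved it for mean convex surfaces, Colding--Minicozzi \cite{CM} for flows in $\R^3$ and $\R^4$ with only spherical and cylindrical singularities, and Bamler--Kleiner \cite{BK} for the inner and outer flows of all closed embedded surfaces in $\R^3$. For $2\le n\le6$, Chodosh--Daniels-Holgate--Schulze \cite{CDS} showed that the outermost flows from an isolated conical singularity are instantly smooth. The general theory of Brakke \cite{Bra} and Ilmanen \cite{Il94} gives smoothness only at almost every \emph{point}; see \cite{Il95} for a discussion. In high dimensions, Vel\'azquez \cite{Vel} constructed flows whose first singularity is modeled on a Simons cone, and Angenent--Daskalopoulos--Sesum \cite{ADS21} continued such a flow smoothly past the singular time. Park \cite{Park} recently showed that singularities modeled on minimizing quadratic cones are not generic. Tsiamis \cite{Ts} prescribed the singular set of a flow at the first singular time in a perturbed metric. We know of no earlier example of a smooth hypersurface without boundary whose flow is nonfattening and singular throughout a time interval.

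It is useful to compare conclusion (1) with the theorem of Hershkovits--White \cite{HW}, which excludes fattening when every singularity has a mean convex or mean concave neighborhood. That criterion is not available here, because our singular points are fixed by a symmetry which reverses the sign of the mean curvature. Instead, Proposition \ref{p:nonfat} proves nonfattening for a class of $O(m)\times O(m)$-invariant perturbations of $\{|x_1|=|x_2|\}\times\R^k$, where $x_1,x_2\in\R^m$. It requires no classification of singularities. For minimal hypersurfaces, such perturbations, with slices resembling Hardt--Simon leaves \cite{HS} of varying size, appear in work of Simon \cite{Sim} and Sz\'ekelyhidi \cite{Sz}.

The mechanism behind conclusion (2) is topological, and resembles the dipoles of the theory of harmonic maps \cite{BCL}. The symmetries force $M_t$ to contain a fixed geodesic, and at regular points of this geodesic the unit normal can only be $e_y$ or $-e_y$ for a fixed coordinate direction $y$. Initially the normal is $e_y$ along the whole geodesic. Near one point, however, $M$ is a smoothing at a very small scale of a graphical cone, and the self-expander coming out of that cone has normal $-e_y$. The flow follows the expander, so the normal flips at this point while it is still $e_y$ at another. As long as this lasts, there is a singular point in between.

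To prove nonfattening we use the smooth graphical approximations of Evans--Spruck \cite{ES}, modified so that they live in a space form in the spherical case too. We show that they keep all their principal curvatures between the two rotational ones. Related inequalities for convex flows appear in \cite{ADS19,DH}. Our proof uses Andrews' refinement \cite{And} of the tensor maximum principle, and the cancellation in it parallels Brendle's estimate for the inscribed radius \cite{Bre}. The pinching makes $(|x_1||x_2|)^{-9/4}$ a barrier for the linearized flow, which bounds the gradient of the level set function from below.

\section{Preliminaries}

\subsection{Notations}
Fix integers $m\ge6$ and $j\in\{1,2\}$. We write
\[
X=(x,y,z)\in\R^{2m}\times\R\times\R^j,\qquad x=(x_1,x_2)\in\R^m\times\R^m,
\]
and $r_i=|x_i|$, $s_i=r_i^2$, $\jX=(1+|X|^2)^{1/2}$. We treat two ambient spaces $\cN$ of dimension $n+1$ together:
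\begin{itemize}
\item[(E)] $\cN=\R^{2m+1+j}$, with $n=2m+j$ and curvature $\bar c=0$;
\item[(S)] $\cN=\{(X,w)\in\R^{2m+1+j}\times\mathbb{C}:|X|^2+|w|^2=1\}$, with $n=2m+1+j$ and curvature $\bar c=1$.
\end{itemize}
These cover all dimensions in Theorems \ref{t:S} and \ref{t:E}. In both cases $X$ is regarded as a function on $\cN$. Set
\[
\cA=\{r_1r_2=0\},\qquad \cP=\{x=0,\ y=0\},\qquad \sigma(x_1,x_2,y,z)=(x_2,x_1,-y,z),
\]
where the isometry $\sigma$ fixes $w$ in case (S). A function on $\cN$ is \emph{invariant} if it depends only on $(s_1,s_2,y,z)$, and \emph{odd} if it changes sign under $\sigma$.

We use $D$ for Euclidean derivatives, $\bn$ for ambient ones, and $\nabla,\Delta$ for derivatives along a hypersurface. For a unit normal $\nu$ we put $A=\bn\nu$ and $H=\operatorname{tr}A$, so that the flow has velocity $-H\nu$. We write $\Box=\partial_t-\Delta$, with $\partial_t$ taken along normal trajectories. If $\varphi$ is an ambient function, then $-\Box\varphi$ is the tangential trace of $\bn^2\varphi$.

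\subsection{Pseudolocality for MCF}
We use the following standard combination of pseudolocality (\cite[Section 7]{CY}; see also \cite{INS}) with the local derivative estimates of \cite{EH91}.

\begin{thm}\label{t:pseudo}
Given $K\ge1$, $\beta>0$ and the dimension, there is $T>0$ with the following property. Consider a relatively compact ball $B_{1/K}(p)$ in a Riemannian manifold, on which the injectivity radius is at least $1/K$ and the curvature and its first ten derivatives are bounded by $K$. Let $\{\Sigma_t\}$ be a smooth, properly embedded MCF in this ball. Suppose that $\Sigma_0$ is empty, or is the zero set of a function $\Psi$ with $|\bn\Psi|\ge1/K$ and $|\bn^i\Psi|\le K$ for $1\le i\le10$. Then, for $t\le T$, the hypersurface $\Sigma_t$ agrees in $B_{1/(2K)}(p)$ with a normal graph over a part of $\Sigma_0$ of $C^4$ norm at most $\beta$.
\end{thm}

\subsection{Level Set Flow and Graphical Approximation}\label{s:approx}
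Let $U_0$ be a smooth invariant function on $\cN$ whose derivatives of each positive order are bounded. The equation
\begin{equation}\label{e:lsf}
\partial_tU=|\bn U|\Div\frac{\bn U}{|\bn U|},\qquad U(\cdot,0)=U_0,
\end{equation}
has a unique viscosity solution which is Lipschitz on bounded time intervals \cite{CGG,ES,Il92}. If $|U_0|$ is bounded away from zero outside each uniform neighborhood of $M=\{U_0=0\}$, then $M_t=\{U(\cdot,t)=0\}$ is the level set flow of $M$.

We approximate $U$ by smooth flows in $\hat\cN=\cN\times\R$, whose last coordinate is denoted by $\zeta$. In case (E) we use the product metric and set $h=1$. In case (S), write $w=|w|e^{i\theta}$. The round metric is $g_B+|w|^2d\theta^2$, where $g_B$ is the hemisphere metric on $\{|X|<1\}$. Fix a smooth function $h$ of $|X|$, with values in $(0,1]$, equal to $|w|$ for $|X|\le4/5$ and to $1$ for $|X|\ge9/10$. Give $\hat\cN$ the metric
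\[
g_B+h^{-2}|w|^2d\theta^2+h^2d\zeta^2 .
\]
This is smooth, being the product metric near $w=0$. It has the same volume form as the product metric, and it gives invariant functions the same gradients. Consequently, in both cases, the graphs
\[
\Sigma^\eps_t=\{U^\eps(\cdot,t)-\eps\zeta=0\}\subset\hat\cN,\qquad 0<\eps\le1,
\]
of invariant functions $U^\eps$ form a MCF exactly when
\begin{equation}\label{e:approx}
\partial_tU^\eps=W\Div\frac{\bn U^\eps}{W},\qquad W=\big(|\bn U^\eps|^2+\eps^2h^{-2}\big)^{1/2}.
\end{equation}
We orient $\Sigma^\eps_t$ by the gradient of $U^\eps-\eps\zeta$. The function $J=1/W$ is the normal component of the Killing field $-\eps^{-1}\partial_\zeta$, so
\begin{equation}\label{e:J}
\Box J=\big(|A|^2+\operatorname{Ric}(\nu,\nu)\big)J,\qquad 0<J\le1/\eps .
\end{equation}

Let $U^\eps$ solve \eqref{e:approx} with initial value $U_0$. The maximum principle, applied to \eqref{e:J} and to $\partial_tU^\eps$, gives $W\le Ce^{Ct}$ and $|\partial_tU^\eps|\le C$ with $C$ independent of $\eps$. For fixed $\eps$ the equation is therefore uniformly parabolic on bounded time intervals, and $U^\eps$ is smooth for all time (see \cite{EH89} in case (E)). The right side of \eqref{e:approx} equals
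\[
\bar\Delta U^\eps-W^{-2}\,\bn^2U^\eps(\bn U^\eps,\bn U^\eps)+O(\eps).
\]
Thus, as in \cite[Section 4]{ES}, every limit as $\eps\to0$ is a viscosity solution of \eqref{e:lsf}, and $U^\eps\to U$ locally uniformly. By uniqueness, $U^\eps$ and $U$ are invariant, and they are odd if $U_0$ is odd.

The reason for our choice of metric in case (S) is the following. Over $\{|X|<4/5\}$ it is the product of the circle $d\theta^2$ with $g_B+|w|^2d\zeta^2$, and the second factor is locally isometric to the unit sphere by $(X,\zeta)\mapsto(X,|w|e^{i\zeta})$. Over this region we always discard the circle. Hence, in both cases, \emph{$\Sigma^\eps_t\cap\{|X|<4/5\}$ is a MCF of dimension $N=2m+1+j$ in a space of constant curvature $\bar c$.}

\subsection{Parabolic Maximum Principles}
On an $O(m)\times O(m)$-invariant hypersurface, put
\[
\ell_i=\nabla\log r_i,\qquad \kappa_i=\nu(\log r_i)
\]
where $r_i>0$. Then $\kappa_i$ is the principal curvature in the $m-1$ directions tangent to the orbit of the $i$-th factor $O(m)$. We call the hypersurface \emph{pinched} if, where $r_1r_2>0$, all its principal curvatures lie in $[\kappa_2,\kappa_1]$. In dimension $N$ there are $N-2(m-1)=j+3\le m-1$ remaining principal curvatures, so pinching implies
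\begin{equation}\label{e:Abound}
|A|^2\le2(m-1)(\kappa_1^2+\kappa_2^2).
\end{equation}

\begin{lem}[Preservation of pinching]\label{l:pres}
Suppose that $\Sigma^\eps_t\cap\{|X|\le1/2\}$ is pinched at $t=0$, and is pinched along $\{|X|=1/2\}$ for $t\in[0,T]$. Then it is pinched for all $t\in[0,T]$.
\end{lem}

\begin{proof}
We prove $A\le\kappa_1$. The other inequality follows by exchanging the factors and reversing $\nu$. Write $r,\ell,\kappa$ for $r_1,\ell_1,\kappa_1$, and regard the space form locally as Euclidean space or its unit sphere, with position vector $\xi$. We have the standard equations (see \cite{Hu} for the third)
\[
\Box\xi=N\bar c\,\xi,\qquad \Box\nu=|A|^2\nu+2\bar cH\xi,\qquad \Box A=(|A|^2-N\bar c)A+2\bar cH\operatorname{Id},
\]
where $A$ is viewed as an endomorphism. The $x_1$-component of $\nu$ is $\kappa x_1$, and $|\nabla x_1|^2=m-1+|\nabla r|^2$. Differentiating the first relation and using the second, we obtain
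\begin{align}
\nabla\kappa&=(A-\kappa)\ell,\label{e:dk}\\
\Box\kappa&=(|A|^2-N\bar c)\kappa+2\bar cH+2\langle(A-\kappa)\ell,\ell\rangle,\label{e:boxk}\\
\Box r&=N\bar c\,r-(m-1)/r.\label{e:boxr}
\end{align}

The region under consideration is compact. Fix $\Lambda>\max|A|^2$ on it and $\beta>0$, and set
\[
\varphi=\beta e^{\Lambda t}/r,\qquad \Theta=(\varphi+\kappa)\operatorname{Id}-A .
\]
Then $\Theta>0$ on the parabolic boundary, and also near $\{r=0\}$ because $|\kappa|\le|A|$. If $\Theta$ is not positive everywhere, there is a first time at which it has a unit null vector $e$, at an interior point with $r>0$. Put $\omega=-\ell+\langle\ell,e\rangle e$, and extend $e$ to a vector field $V$ with $\nabla_vV=\langle v,e\rangle\omega$ at this point. The function $\Theta(V,V)$ is nonnegative up to this time and vanishes at the point. Hence $(\nabla\Theta)(e,e)=0$ and
\begin{equation}\label{e:null}
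0\ge(\Box\Theta)(e,e)-4(\nabla_e\Theta)(e,\omega)-2\Theta(\omega,\omega).
\end{equation}
By \eqref{e:dk}, $\nabla(\varphi+\kappa)=-\Theta\ell$. Since $\omega\perp e$, the Codazzi equation gives
\[
(\nabla_e\Theta)(e,\omega)=-(\nabla_\omega A)(e,e)=-\nabla_\omega(\varphi+\kappa)=\Theta(\ell,\omega)=-\Theta(\ell,\ell).
\]
Also $\Theta(\omega,\omega)=\Theta(\ell,\ell)$. Using \eqref{e:boxk}, inequality \eqref{e:null} becomes
\begin{align*}
0&\ge\Box\varphi-(|A|^2-N\bar c)\varphi+2\langle(A-\kappa)\ell,\ell\rangle+2\Theta(\ell,\ell)\\
&=\Box\varphi-(|A|^2-N\bar c)\varphi+2|\ell|^2\varphi .
\end{align*}
By \eqref{e:boxr}, $\Box\varphi=(\Lambda-N\bar c+(m-1)r^{-2}-2|\ell|^2)\varphi$. We conclude that $0\ge\Lambda+(m-1)r^{-2}-|A|^2$, a contradiction. So $\Theta>0$, and we let $\beta\to0$.
\end{proof}

Next we give a sufficient condition for pinching which is stable under perturbation. For a function $f(s_1,s_2,Y)$, where $Y\in\R^d$, and for $\varrho>0$, define the pointwise seminorm
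\[
[f]_\varrho=\max_{i,k}\big\{|f_{s_i}|,\ \varrho^{-1}|D_Yf|,\ \varrho^2|f_{s_is_k}|,\ \varrho|D_Yf_{s_i}|,\ |D_Y^2f|\big\}.
\]
It is unchanged when $(x,Y,\varrho)$ is multiplied by $\lambda$ and $f$ by $\lambda^2$.

\begin{lem}[Criterion for pinching]\label{l:crit}
Let $\Sigma$ be a regular zero set of $\Psi=s_1-s_2+f(s_1,s_2,Y)$, either in $\R^{2m}\times\R^d$ or in its unit sphere, oriented by the gradient of $\Psi$. Then $\Sigma$ is pinched at every point where $[f]_\varrho\le1/40$ for some $\varrho\ge|x|$.
\end{lem}

\begin{proof}
In both cases $A$ is a positive multiple of $D^2\Psi|_{T\Sigma}$ plus a multiple of the metric. Thus, for a tangent vector $v=(v_1,v_2,v_Y)$, the number $A(v,v)-\kappa_1|v|^2$ has the sign of
\begin{multline*}
D^2\Psi(v,v)-2(1+f_{s_1})|v|^2\\
=-2(2+f_{s_1}-f_{s_2})|v_2|^2-2(1+f_{s_1})|v_Y|^2+\mathcal{E}.
\end{multline*}
Here $\mathcal{E}$ is the Hessian of $f$ in the variables $(s_1,s_2,Y)$, evaluated on $(\varrho\alpha_1,\varrho\alpha_2,v_Y)$ with $\alpha_i=2x_i\cdot v_i/\varrho$. We have $|\alpha_2|\le2|v_2|$, and the relation $D\Psi\cdot v=0$ gives $|\alpha_1|\le2|\alpha_2|+|v_Y|$. Therefore
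\[
|\mathcal{E}|\le\tfrac1{40}\big(|\alpha_1|+|\alpha_2|+|v_Y|\big)^2\le\tfrac1{40}\big(6|v_2|+2|v_Y|\big)^2\le|v_2|^2+|v_Y|^2 ,
\]
and $A\le\kappa_1$. The same argument for $-\Psi$ gives $A\ge\kappa_2$.
\end{proof}

The last lemma provides the barrier for \eqref{e:J}.

\begin{lem}[Barrier]\label{l:bar}
For $\zeta_0\in\R$ let $B=(r_1r_2)^{-9/4}\jX^5\cosh(\zeta-\zeta_0)$. On $\Sigma^\eps_t\cap\{r_1r_2>0\}$,
\[
\Box B\ge\big(2(m-1)(\kappa_1^2+\kappa_2^2)-C\big)B,\qquad C=C(n).
\]
\end{lem}

\begin{proof}
Put $S=r_1^{-2}+r_2^{-2}$. The components of $x$ have bounded Hessians on $\hat\cN$, and $|\nabla x_i|^2=m-1+|\nabla r_i|^2$. Hence
\[
\Box\log r_i=-(m-1)r_i^{-2}+|\ell_i|^2+O(r_i^{-1}).
\]
Moreover $\langle\bn r_i,\bn r_k\rangle=\delta_{ik}-\bar c\,r_ir_k$, which gives
\[
|\ell_i|^2=r_i^{-2}-\kappa_i^2-\bar c,\qquad \langle\ell_1,\ell_2\rangle=-\kappa_1\kappa_2-\bar c,\qquad r_1^2\kappa_1^2+r_2^2\kappa_2^2\le1 .
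\]
By Cauchy--Schwarz, the last inequality implies $(|\kappa_1|+|\kappa_2|)^2\le S$. For $G=(r_1r_2)^{-q}$ we get
\begin{align*}
\frac{\Box G}{G}&=\Box\log G-q^2|\ell_1+\ell_2|^2\\
&=q(m-2-q)S+q(q+1)(\kappa_1^2+\kappa_2^2)+2q^2\kappa_1\kappa_2+O(1+\sqrt S).
\end{align*}
Take $q=9/4$ and subtract $2(m-1)(\kappa_1^2+\kappa_2^2)$. Apart from the error term, the result is
\[
\tfrac1{16}\big(63S-43(\kappa_1^2+\kappa_2^2)+162\kappa_1\kappa_2\big)+(m-6)\big(\tfrac94S-2(\kappa_1^2+\kappa_2^2)\big).
\]
This is at least $S/16$, because
\[
43(\kappa_1^2+\kappa_2^2)+162|\kappa_1\kappa_2|=43(|\kappa_1|+|\kappa_2|)^2+76|\kappa_1\kappa_2|\le62S .
\]
The factor $\psi=\jX^5\cosh(\zeta-\zeta_0)$ satisfies $|\bn\psi|+|\bn^2\psi|\le C\psi$, and $|\nabla G|\le C\sqrt S\,G$. Multiplying by $\psi$ thus adds only another error $O(1+\sqrt S)$. Since $S/16-C(1+\sqrt S)$ is bounded below, the lemma follows.
\end{proof}

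\section{Nonfattening}

In this section we prove the following criterion. It will be important that the time $T$ does not depend on a lower bound for $\varrho$ in $\{|X|<1/4\}$.

\begin{prop}\label{p:nonfat}
For every $\delta\in(0,1)$ there is $T=T(\delta,n)>0$ with the following property. Let $U_0$ be as in Section \ref{s:approx}, and suppose that:
\begin{enumerate}
\item[(a)] on $\{|X|\le3/4\}$ we have $U_0=s_1-s_2+f$ with $[f]_\varrho\le1/200$, where $Y=(y,z)$ and $\varrho\ge|x|$ is a positive continuous function;
\item[(b)] on $\{1/4\le|X|\le3/4\}$ we have $\delta\le\varrho\le1/\delta$ and $|\bn U_0|\ge\delta$;
\item[(c)] on $\{|X|\ge1/4\}$ we have $|\bn^iU_0|\le1/\delta$ for $1\le i\le10$, and $|\bn U_0|\ge\delta$ wherever $|U_0|\le\delta$.
\end{enumerate}
Then $M_t=\{U(\cdot,t)=0\}$ is the level set flow of $\{U_0=0\}$. For $0<t\le T$ the sets $M_t\setminus\cA$ form a smooth embedded MCF, across which $U$ changes sign.
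\end{prop}

\begin{proof}
By (c) and compactness of $\{|X|\le1\}$, points where $|U_0|$ is small are close to $\{U_0=0\}$. This gives the first assertion. Below, $C$ and $T$ depend only on $\delta$ and $n$, while $\eps$ is small depending on $U_0$.

\emph{Step 1: $\Sigma^\eps_t\cap\{|X|\le1/2\}$ is pinched for $t\le T$.} The hypersurface $\Sigma_0^\eps$ is the zero set of
\[
\Psi_0=s_1-s_2+f-\eps\zeta .
\]
We apply Lemma \ref{l:crit} with $Y=(y,z,\zeta)$ in case (E). In case (S) we take $Y=(y,z,w)$ and regard $\zeta$ as a local branch of $\arg w$. For small $\eps$ we have $[f-\eps\zeta]_\varrho\le1/100$ on $\{|X|\le3/4\}$, so $\Sigma_0^\eps$ is pinched there.

Let $\beta>0$. By (b), (c) and Theorem \ref{t:pseudo}, for $t\le T(\delta,n,\beta)$ the hypersurface $\Sigma_t^\eps$ is, in a uniform neighborhood of $\{|X|=1/2\}$, the normal graph over $\Sigma_0^\eps$ of a function $u$ with $\|u\|_{C^4}\le\beta$. In this region let $\pi$ be the nearest point projection to $\Sigma_0^\eps$, which is defined in a tubular neighborhood of uniform width, and set
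\[
E(p)=-\Psi_0\big(\exp_{\pi(p)}(u\nu)\big).
\]
Then $E$ is $O(m)\times O(m)$-invariant and $\|E\|_{C^4}\le C\beta$. For small $\beta$, the hypersurface $\Sigma_t^\eps$ is locally the regular zero set of $\Psi_0+E$. In case (S), extend $E$ off the unit sphere to be constant along rays.

If $g$ is a smooth even function of $r$ and $s=r^2$, then
\[
\partial_sg=\frac12\int_0^1g''(\tau r)\,d\tau .
\]
Applying this at most twice near the axes, we see that the derivatives of $E$ of order at most two in $(s_1,s_2,Y)$ are bounded by $C\beta$. By (b), $[E]_\varrho\le C\beta$ on $\Sigma^\eps_t\cap\{|X|=1/2\}$. Fix $\beta$ with $C\beta\le1/100$. Lemma \ref{l:crit} shows that $\Sigma^\eps_t$ is pinched along $\{|X|=1/2\}$, and Lemma \ref{l:pres} completes the step.

\emph{Step 2: for $t\le T$, at points of $\Sigma_t^\eps$ with $r_1r_2>0$ and $|\eps\zeta|\le\delta/2$,}
\begin{equation}\label{e:curv}
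|A|^2\le2(m-1)(\kappa_1^2+\kappa_2^2)+C .
\end{equation}
If $|X|\le1/2$, this is \eqref{e:Abound}. Otherwise consider the ball of radius $\delta^2/8$ in $\hat\cN$ about the point. If $\Sigma^\eps_0$ meets this ball, then (c) shows that $|U_0|\le\delta/2+C\eps+\delta/4\le\delta$ on the ball, and hence $|\bn U_0|\ge\delta$ on it. So Theorem \ref{t:pseudo} applies whether or not $\Sigma_0^\eps$ meets the ball. After decreasing $T$, it gives $|A|\le C$.

\emph{Step 3: for $t\le T$, at points of $\cN\setminus\cA$ with $|U^\eps|\le\delta/4$,}
\begin{equation}\label{e:grad}
\big(|\bn U^\eps|^2+\eps^2h^{-2}\big)^{1/2}\ge C^{-1}(r_1r_2)^{9/4}\jX^{-5}.
\end{equation}
Fix $\zeta_0$ with $|\eps\zeta_0|\le\delta/4$, and let $B$ be as in Lemma \ref{l:bar}. We claim that
\[
J<\tilde B:=\Lambda e^{\Lambda t}B
\]
on $\Sigma^\eps_t\cap\{r_1r_2>0\}$ for a large constant $\Lambda=\Lambda(\delta,n)\ge1$.

Recall that $J\le1/\eps$, and note that $B\ge\jX^{1/2}\cosh(\zeta-\zeta_0)$. Hence the set of spacetime points with $t\le T$ at which the claim fails is compact and avoids $\{r_1r_2=0\}$. It lies in $\{|\eps\zeta|<\delta/2\}$ as soon as $\cosh(\delta/(4\eps))>1/\eps$. At $t=0$ and $|\eps\zeta|\le\delta/2$, hypothesis (c) gives $J\le1/\delta$ where $|X|\ge1/4$, and (a) gives $J\le C/|x|$ where $|X|\le1/4$. Thus the claim holds at $t=0$ if $\Lambda$ is large. At a first point where $J=\tilde B$, Lemma \ref{l:bar}, \eqref{e:J} and \eqref{e:curv} would give
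\[
0\ge\Box(\tilde B-J)\ge(\Lambda-C)\tilde B ,
\]
which is impossible for $\Lambda>C$. This proves the claim. Choosing $\zeta_0=\zeta$ at a given point yields \eqref{e:grad}.

\emph{Step 4: passage to the limit.} Let $0<t_1\le T$ and $p\in M_{t_1}\setminus\cA$. In a fixed neighborhood of $(p,t_1)$ in $\cN\times(0,T]$ we have $|U^\eps|\le\delta/4$ for small $\eps$. By \eqref{e:grad}, $|\bn U^\eps|\ge b$ there, with $b>0$ independent of $\eps$. Since $|\kappa_i|\le1/r_i$, estimate \eqref{e:curv} and the interior estimates of \cite{EH91} bound the curvature of $\Sigma^\eps_t$ and all its derivatives over a smaller neighborhood, uniformly in $\eps$.

The level sets of $U^\eps(\cdot,t)$ are uniformly transverse slices of $\Sigma^\eps_t$, so they too have bounded curvature. They are embedded and pairwise disjoint. Hence their tangent planes at points a distance $d$ apart differ by $O(\sqrt d)$, since otherwise they would cross. In time, the points and normals of $\Sigma^\eps_t$ move with bounded speed. It follows that the continuous fields $\bn U^\eps/|\bn U^\eps|$ are equicontinuous near $(p,t_1)$.

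Along a subsequence there is therefore a coordinate direction $e$ with $\partial_eU^\eps\ge b/2$ in a fixed neighborhood of $(p,t_1)$. There $U$ is strictly increasing in the direction $e$. The zero sets of $U^\eps$ are graphs in this direction, with uniform bounds on all derivatives, and they converge to the zero set of $U$. So this zero set is a smooth family of graphs across which $U$ changes sign. As a smooth level set flow, it moves by mean curvature.
\end{proof}

\section{Persistent Singularities}

We now define the initial hypersurfaces. For a parameter $a\in(0,1]$ let
\[
\eta=\begin{cases}\frac1{10}\jX\big(a+\sin^2\log\jX\big)&\text{in case (E)},\\[2pt]
\frac1{10}\big(a+|z|^2\big)&\text{in case (S)},\end{cases}
\qquad \varrho=\big(|x|^2+y^2+\eta^2\big)^{1/2}.
\]
In both cases $|D\eta|\le3/10$. For a small constant $c>0$, put
\begin{equation}\label{e:F}
F=|x_1|^2-|x_2|^2+c\,y\,(2\eta-\varrho),\qquad M=\{F=0\}\subset\cN .
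\end{equation}
The function $F$ is real analytic, invariant and odd. Along $\cP$ we have $DF=c\eta\,e_y$.

\begin{lem}\label{l:F}
There is $c>0$, independent of $a$, such that $0$ is a regular value of $F$, the bounds
\begin{equation}\label{e:DF}
|D_xF|\ge|x|,\qquad |D^2F|\le C
\end{equation}
hold with $C$ independent of $a$, and the following is true.
\begin{enumerate}
\item In case (S), $U_0=F$ satisfies the hypotheses of Proposition \ref{p:nonfat} with $\delta$ independent of $a$.
\item In case (E), $|A|\le C(a)/\jX$ on $M$. Let $\lambda_k=2e^{k\pi+1}$, and let $\chi>0$ be a smooth radial function equal to $1$ for $|X|\le3/4$ and to $1/|X|$ for $|X|\ge1$. For large integers $k$,
\[
U_0(X)=\chi(X)\,\lambda_k^{-2}F(\lambda_kX)
\]
satisfies the hypotheses of Proposition \ref{p:nonfat} with $\delta$ independent of $k$.
\end{enumerate}
\end{lem}

\begin{proof}
Together with $F$ we consider a limiting function $F_*$ on $\{X\ne0\}$. It is obtained by setting $a=0$ in case (S), and by replacing $\jX$ with $|X|$ in case (E). The next three paragraphs apply to $F_*$ as well.

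\emph{The seminorm.} Say that $g$ has order $d$ if $|\partial_s^\alpha D_Y^\gamma g|\le C\varrho^{\,d-2|\alpha|-|\gamma|}$ for $|\alpha|+|\gamma|\le2$, with $C$ independent of $a$. Orders add under multiplication. Clearly $s_i$ has order $2$ and $y$ has order $1$. The function $\eta$ has order $1$, since $\eta\le\varrho\le2\jX$ and
\[
|\partial_s^\alpha D_Y^\gamma\eta|\le C\jX^{1-2|\alpha|-|\gamma|}.
\]
Thus $\varrho^2$ has order $2$, $\varrho$ has order $1$, and $y(2\eta-\varrho)$ has order $2$. So $f=cy(2\eta-\varrho)$ satisfies $[f]_\varrho\le Cc\le1/200$ for small $c$. This also gives \eqref{e:DF}.

\emph{Zero is a regular value.} At a critical point with $F=0$ we have $x=0$. In case (E) this follows from \eqref{e:DF}. In case (S), $DF=\lambda X$ with $\lambda=X\cdot DF=2F+O(c)=O(c)$, while $D_{x_i}F=(\pm2+O(c))x_i$, so again $x=0$ for small $c$. On $\{x=0\}$,
\[
F=\frac{c}{2\eta+\varrho}\,y\,(\sqrt3\eta-y)(\sqrt3\eta+y).
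\]
No two of the last three factors vanish together, since $\varrho>0$. Each has nonzero gradient along $\{x=0\}$ where it vanishes. Indeed $3|\bn\eta|^2\le27/100$, while at such points $|\bn y|^2=1-\bar cy^2\ge22/25$, because $\eta\le1/5$ in case (S).

\emph{No critical points in the collar.} Consider $F$ or $F_*$ on $\{1/4\le|X|\le3/4\}$ in case (S), and $F_*$ on $\{e/2\le|X|\le3e/2\}$ in case (E). In these regions $D_z\eta$ is a positive multiple of $z$; in case (E) this is because $0<\log|X|<\pi/2$. At a critical point the derivative with respect to $X$ vanishes, so $x=0$. Then $y\ne0$, since otherwise the $y$-derivative is $c\eta>0$. The $z$-derivative is $cy(2-\eta/\varrho)D_z\eta$, so $z=0$. Hence $|y|=|X|$ and $\eta\le\frac25|y|$. But then the $y$-derivative is $c$ times
\[
2\eta-\varrho-\frac{y^2}{\varrho}+y\Big(2-\frac\eta\varrho\Big)\partial_y\eta\le\frac45|y|-2|y|+\frac35|y|<0,
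\]
a contradiction.

In case (S), $F$ depends smoothly on $a\in[0,1]$ over the compact set $\{|X|\ge1/4\}$, and (1) follows by compactness.

In case (E), $e^{-2k\pi}F(e^{k\pi}X)\to F_*(X)$ smoothly on compact subsets of $\{X\ne0\}$. Since $0$ is a regular value of both $F$ and $F_*$, it follows that
\[
|D^iF|\le C(a,i)\jX^{2-i},\qquad |F|+|DF|^2\ge C(a)^{-1}\jX^2 .
\]
These bounds give the curvature decay and hypothesis (c). Hypothesis (a) is scale invariant. Hypothesis (b) holds for large $k$ because $\varrho\ge a|X|/10$ and $F_*$ has no critical points in the collar above.
\end{proof}

We fix this value of $c$. For $p\in\cP$ and $\rho>0$, let
\[
V_\rho(p)=\{|x|+|z-z(p)|<y<\rho\}.
\]
Given a solution $U$ of \eqref{e:lsf}, we call $p$ \emph{positive at time $t$} if $U(\cdot,t)\ge0$ on some $V_\rho(p)$, and \emph{negative at time $t$} if $U(\cdot,t)\le0$ on some $V_\rho(p)$.

Next we choose a scale $L$ and two points $p_0,p_1\in\cP$. In case (S), let $L=1$, $z(p_0)=0$ and $|z(p_1)|=1/2$, with $w>0$ at both points. In case (E), let $L=e^{k\pi}$ for any integer $k\ge1$, and take $p_0,p_1$ on one ray from the origin with $\langle p_0\rangle=L$ and $\langle p_1\rangle=eL$. Then $\eta\ge L/C$ within distance $L/4$ of $p_1$. Within distance $L/4$ of $p_0$ we have
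\begin{equation}\label{e:eta}
\eta\le C\Big(aL+\frac{|X-X(p_0)|^2}{L}\Big),\qquad |D^i\eta|\le C_iL^{1-i}.
\end{equation}
These constants are independent of $a$ and $L$.

\begin{lem}\label{l:flip}
There is $T_1\in(0,1)$, independent of $a$ and $L$, with the following property. Let $U_0$ be as in Section \ref{s:approx}, odd, and equal to $F$ on $\{|X|\le5L\}$. Then $p_1$ is positive for $0\le t\le T_1L^2$, and $p_0$ is negative for $a^2L^2/T_1\le t\le T_1L^2$.
\end{lem}

\begin{proof}
By oddness, $\Sigma^\eps_t$ contains $(p_0,0)$ and $(p_1,0)$ at all times.

For the first assertion, rescale so that $L=1$. Near $p_1$ the derivatives of $F$ are uniformly bounded, and $DF(p_1)=c\eta e_y$ with $\eta\ge1/C$. By Theorem \ref{t:pseudo}, if $T_1$ and $\eps$ are small, then for $t\le T_1$ the hypersurface $\Sigma^\eps_t$ is a graph $y=u(x,z,\zeta)$ of slope at most $1/2$ in a fixed neighborhood of $(p_1,0)$. By continuity in $t$, the function $U^\eps-\eps\zeta$ is positive above this graph. Thus $U^\eps>0$ on a fixed set $V_\rho(p_1)$, and we let $\eps\to0$.

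Suppose that the second assertion fails for $T_1=1/i$, for every large $i$. We obtain parameters $a_i,L_i$, solutions $U_i$ and times $t_i=\tau_i^2$ at which $p_0$ is not negative, with
\[
\tau_i/L_i\to0,\qquad a_iL_i/\tau_i\to0 .
\]
Choose $\eps_i\le\min\{1,\tau_i/i\}$ so small that
\begin{equation}\label{e:contra}
U_i^{\eps_i}(\cdot,t_i)>0\quad\text{at some point of }V_{\tau_i/i}(p_0).
\end{equation}
Let $\Gamma^i_t$ be the flow $\Sigma_t^{\eps_i}$, rescaled parabolically by $1/\tau_i$ about $(p_0,0)$ in the coordinates $(X,\zeta)$. The ambient metrics converge smoothly to the Euclidean metric of $\R^{N+1}$. By \eqref{e:eta}, the rescalings of $\eta$ tend to zero in $C^\infty_{\mathrm{loc}}$. Hence the rescaled defining functions $\Psi_i$ of $\Gamma^i_0$, obtained from $\tau_i^{-2}(F-\eps_i\zeta)$, converge to
\[
\Psi_\infty=|x_1|^2-|x_2|^2-c\,y\,(|x|^2+y^2)^{1/2}.
\]
The convergence is locally uniform, and smooth away from $\{x=0,y=0\}$. Away from that set $\partial_y\Psi_\infty<0$. So $\{\Psi_\infty=0\}$ is an entire graph $y=u_0(x)$, with $\Psi_\infty<0$ above it. The function $u_0$ is homogeneous of degree one and smooth for $x\ne0$, hence Lipschitz.

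Let $\Gamma_t=\{y=u(x,t)\}$ be the smooth graphical flow coming out of this cone \cite{EH89}. It is the level set flow of the cone, since its vertical translates are barriers at positive distance. By uniqueness $u$ inherits the symmetries of $u_0$, so $u(0,t)=0$ and $Du(0,t)=0$.

We claim that $\Gamma^i_t\to\Gamma_t$ smoothly with multiplicity one for $0<t<2$. By \eqref{e:DF}, the unit vector field $\bn\Psi_i/|\bn\Psi_i|$ has divergence bounded in absolute value by $C/|x|$. The divergence theorem on $B_R\cap\{\Psi_i<0\}$ shows that, for fixed $R$ and large $i$, the area of $\Gamma^i_0\cap B_R$ is at most $CR^N$. So a subsequence converges to an integral Brakke flow \cite{Il94}, which by the avoidance principle is supported in $\Gamma_t$. At almost every time its first variation is absolutely continuous. By the constancy theorem, it is then a constant integer multiple of the connected hypersurface $\Gamma_t$. This integer is $1$, since Theorem \ref{t:pseudo}, applied at a large scale about a point of the cone with $|x|$ large, shows that there is a single sheet near that point for $t\le2$. White's local regularity theorem \cite{Wh05} now proves the claim.

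The hypersurfaces $\Gamma^i_1$ pass through the origin, where $\Gamma_1$ is tangent to $\{y=0\}$. So there is $\rho>0$ such that $\Gamma^i_1$ misses the connected set $V_\rho(0)\times\{0\}$ for large $i$. Choose $s>\rho$ so large that the closed ball of radius $2\sqrt N$ about $se_y$ lies in $\{\Psi_\infty<0\}$. By comparison with shrinking spheres, $se_y$ is on the negative side of $\Gamma^i_1$ for large $i$. The segment from $se_y$ to $\frac\rho2e_y$ misses $\Gamma_1$, and hence misses $\Gamma^i_1$ for large $i$. Thus all of $V_\rho(0)\times\{0\}$ is on the negative side of $\Gamma_1^i$, which contradicts \eqref{e:contra}.
\end{proof}

\begin{lem}\label{l:top}
Let $U$ be invariant and odd, and let $M_t=\{U(\cdot,t)=0\}$. Suppose that $p_1$ is positive and $p_0$ is negative at time $t$. Let $I\subset\cP$ be the geodesic segment joining them, and let $Z$ be a closed set with $M_t\setminus\cA\subset Z\subset M_t$. Then $I\subset Z$, and there is a point of $I$ near which $Z$ is not an embedded $C^1$ hypersurface.
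\end{lem}

\begin{proof}
By the symmetries, $U$ vanishes on $\mathcal{C}=\{r_1=r_2,\ y=0\}$. Since $\mathcal{C}\setminus\cA$ is dense in $\mathcal{C}$, we have $I\subset\cP\subset\mathcal{C}\subset Z$. Suppose that $Z$ is an embedded $C^1$ hypersurface near every $p\in I$. The tangent cone of $\mathcal{C}$ at $p$ spans the hyperplane $\{dy=0\}$, so this hyperplane is $T_pZ$. In a small coordinate box about $p$, the set $Z$ is therefore a graph in the $y$-direction.

Let $O_p$ be the part of the box above the graph. Since $\cA$ has codimension at least two, $O_p\setminus\cA$ is connected. The function $U(\cdot,t)$ has no zeros on this set, so it has a constant sign there. This sign is locally constant as a function of $p\in I$, and hence constant on $I$. On the other hand, $O_p\setminus\cA$ meets every $V_\rho(p)$. So the sign is positive at $p_1$ and negative at $p_0$, a contradiction.
\end{proof}

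\begin{proof}[Proof of Theorem \ref{t:S}]
Write $n=2m+1+j$ and take $U_0=F$ in case (S). By Lemma \ref{l:F}, $M$ is a closed, embedded, real analytic hypersurface. Proposition \ref{p:nonfat} gives conclusion (1) on an interval $[0,T]$ independent of $a$, and we may assume $T\le T_1$. Given $t_0\in(0,T)$, choose $a>0$ with $a^2\le T_1t_0$. By Lemma \ref{l:flip}, $p_1$ is positive and $p_0$ is negative at every $t\in[t_0,T]$. Lemma \ref{l:top} gives conclusion (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:E}]
Write $n=2m+j$ and take $a=e^{-\pi}T_1$ in case (E). By Lemma \ref{l:F}, $M$ is a properly embedded real analytic hypersurface with the stated curvature decay. Apply Proposition \ref{p:nonfat} to the functions in Lemma \ref{l:F}(2) and undo the scaling. For all large $k'$, the level set flow $M_t$ of $M$ is then the zero set of the solution with initial value $\chi(X/\lambda_{k'})F(X)$, and conclusion (1) holds for $t\le T\lambda_{k'}^2$, with $T$ independent of $k'$. So it holds for all times.

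Now let $t\ge1$. Since $T_1<1$, there is an integer $k\ge1$ such that $L=e^{k\pi}$ satisfies
\[
a^2L^2/T_1=T_1e^{2(k-1)\pi}\le t\le T_1L^2 .
\]
For large $k'$, the initial value above is odd and equals $F$ on $\{|X|\le5L\}$. Lemmas \ref{l:flip} and \ref{l:top} give conclusion (2) at time $t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:prod}]
Let $M\subset\R^{14}$ be the hypersurface of Theorem \ref{t:E}. The level set flow of $M\times\R^{n-13}$ is $M_t\times\R^{n-13}$, which has the required properties.
\end{proof}

\end{document}
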